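\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\ug}{\mathbf g}
\newcommand{\nn}{\mathbf n}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}{\mathrm{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ric}{\operatorname{Ric}}
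\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[K-theoretic Donaldson invariants via the Dirac operator]
{K-theoretic Donaldson invariants via the Dirac operator on the instanton moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirac operator of the incomplete $L^2$ metric on a regular moduli space of instantons over a closed $4$-manifold is essentially self-adjoint with discrete spectrum. It defines a fundamental class in the $K$-homology of the Uhlenbeck compactification. In rank $2$ its index gives $K$-theoretic Donaldson invariants of smooth $4$-manifolds with a $Spin^c$-structure, as predicted by G\"ottsche, Nakajima and Yoshioka. For a projective surface its kernel is the cohomology of the determinant line bundle on the Gieseker moduli space. The proof uses no gluing theory. It rests on a sharp differential inequality for the Riesz energy of the curvature density.
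\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

G\"ottsche, Nakajima and Yoshioka \cite{GNY} defined the $K$-theoretic Donaldson invariants of a projective surface as holomorphic Euler characteristics of line bundles $\mu(L)$ on moduli spaces of sheaves. Their wallcrossing formula sees the complex structure only through a $Spin^c$-structure. They therefore proposed in \cite[\S1.3]{GNY} that the invariants exist for smooth $4$-manifolds, as indices of Dirac operators on the instanton moduli space $M$. They isolated two missing ingredients. One is a $Spin^c$-structure on $M$ induced by that of the $4$-manifold. The other is a fundamental class in the $K$-homology of the Uhlenbeck compactification $N$, which was not available even when all strata have the expected dimension. Counting dimensions cannot produce such a class, because strata of every codimension contribute to an index.

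The same problem occurs in physics. The partition function of $5$-dimensional supersymmetric Yang-Mills theory on $X\times S^1$ is a generating function of $L^2$-indices of Dirac operators on the noncompact manifolds $M$; see Nekrasov \cite{Nek} and Kim, Manschot, Moore, Tao and Zhang \cite{KMMTZ}. The latter authors evaluate the path integral and recover the algebro-geometric formulas of \cite{GNY,GKW}. But the $L^2$ metric on $M$ is incomplete, and as far as we know it has not been shown that these indices exist.

In this paper we solve both problems. Call a metric on $X$ \emph{regular} if all instantons in all Uhlenbeck strata are irreducible and unobstructed. For such metrics we prove the following.
\begin{enumerate}
\item In any rank, the Dirac operator of the $L^2$ metric is essentially self-adjoint and has compact resolvent. It defines a class in $K_*(N)$ which restricts to the fundamental class of $M$ (Theorem~\ref{thm:main}).
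\item In rank $2$, when $\dim M$ is even, a $Spin^c$-structure on $X$ induces one on $M$, with the dependence conjectured in \cite{GNY} (Proposition~\ref{prop:spinc}). For simply connected $X$ with $b^+>1$, the index of the Dirac operator twisted by $\mu(L)$ is an invariant of the smooth structure. It is polynomial on the multiples of $L$, and its leading term is the Donaldson invariant (Theorem~\ref{thm:inv}).
\item For a projective surface with a regular Hodge metric, the $L^2$ harmonic spinors are, degree by degree, the cohomology groups of $\mu(L)$ on the Gieseker moduli space. In particular the index is the invariant of \cite{GNY} (Theorem~\ref{thm:hodge}, Corollary~\ref{cor:alg}).
\end{enumerate}
We do not prove a wallcrossing or blowup formula for nonalgebraic $X$. Nor do we compare the index with the virtual Euler characteristic when the K\"ahler metric is not regular.

The curvature of the $L^2$ metric was computed by Groisser and Parker \cite{GP}, and the collar of charge one instantons is understood in detail (see \cite{Gr}). Feehan \cite{Fe} proved, under mild hypotheses, that the volume is finite and that the completion is $N$. On the other hand, essential self-adjointness of Dirac operators is known for cone and iterated edge metrics with a spectral condition on the links \cite{Ch,AG,HLV}. To apply these results one would need precise asymptotics of the $L^2$ metric along all bubble trees, which do not seem to be available.

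We avoid any description of the ends. We study instead the single function
\[
U(A)=\iint_{X\times X}\frac{|F_A(x)|^2\,|F_A(y)|^2}{\operatorname{dist}(x,y)}\,dx\,dy ,
\]
with the kernel cut off away from the diagonal. Its reciprocal $\rho$ is comparable to the size of the smallest bubble. We show that, as $\rho\to0$,
\[
\rho\,\Delta\rho\ge(3-o(1))|\nabla\rho|^2,\qquad \Ric=o(\rho^{-2}).
\]
The first inequality is the one satisfied by the distance to a submanifold of codimension four, and here it holds near all strata at once. Both estimates express that $M$ is nearly hyperk\"ahler at small scales: traces over its tangent space are almost unchanged by averaging over the quaternions. After this averaging the leading term of the Ricci curvature cancels, and $-\Delta U$ is bounded below by a sum of squares. A precedent for using the density $|F_A|^2$ is Maciocia's result that its second moment is a hyperk\"ahler potential for instantons on $\R^4$ \cite{Ma}.

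The plan is as follows. Sect.~\ref{sec:back} fixes notation. In Sect.~\ref{sec:ricci} we prove the averaging principle and estimate the Ricci curvature, and in Sect.~\ref{sec:riesz} we study $U$. In Sect.~\ref{sec:inv} we construct the fundamental class and the invariants. Sect.~\ref{sec:alg} treats projective surfaces. Appendix~\ref{app} proves the facts on Dirac operators that we need; it involves no gauge theory.

\section{Background Material}\label{sec:back}

Our general reference is \cite{DK}. Throughout, $X$ is a closed connected oriented smooth $4$-manifold. The Laplacian on functions is $\Delta=\operatorname{div}\nabla$.

\subsection{Moduli spaces}
Let $E\to X$ be a Hermitian bundle of rank at least $2$ and positive instanton number. Let $\g=\mathfrak{su}(E)$, with the inner product $-\tr$. Let $\mathcal A$ be the space of unitary connections inducing a fixed connection on $\det E$, and $\GG$ the group of gauge transformations of determinant one. We write $F=F_A$ for the trace-free curvature.

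To compare different metrics we work in families. Let $T$ be a point or a circle, and let $(g_t)_{t\in T}$ be a smooth family of metrics on $X$. Put
\[
W=\{(A,t)\in\mathcal A\times T\mid \pi^+_tF_A=0\}/\GG,
\]
where $\pi_t^+$ is the projection to $g_t$-self-dual forms. If $T$ is a point we write $M$ for $W$, and all terms below involving a $t$-derivative are absent.

An \emph{ideal instanton} is a solution $(A',t)$ on a bundle $E'$ with the rank and determinant of $E$ and $c_2(E')=c_2(E)-l$, together with $l\ge0$ unordered points of $X$, its \emph{point masses}. By Uhlenbeck's theorem the space of ideal instantons is compact and metrizable \cite[\S4.4]{DK}. Convergence means smooth convergence modulo gauge away from the point masses, together with weak convergence of the measures $|F|^2+8\pi^2\sum\delta_{x_i}$. We let $N$ be the closure of $M$ in this space.

\subsection{The deformation operator}
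We identify vectors with covectors. By a choice of coframe we identify $\Lambda^1_x$ with the quaternions, so that self-dual forms, viewed as skew endomorphisms, are right multiplications and anti-self-dual forms are left multiplications. Then $\HH=\Lambda^0\oplus\Lambda^+$ is a bundle of quaternion algebras acting on $\Lambda^1$ from the right. There is a parallel product
\[
\Lambda^1\times\Lambda^1\to\HH,\qquad \bar\zeta\zeta'=\<\zeta,\zeta'\>+\sqrt2\,(\zeta\wedge\zeta')^+ .
\]
For $a,b\in\Omega^1(\g)$ and an orthonormal coframe $\theta^k$ put
\[
Da=D_Aa=\sum_k\bar\theta^k\nabla_ka=-d_A^*a+\sqrt2\,d_A^+a,\qquad m(a,b)=(D_{A+a}-D_A)b .
\]
Thus $m$ is a pointwise bilinear map to $\HH\otimes\g$. Its real part is $m_0(a,b)=\sum_k[a_k,b_k]$, so $m_0(a,a)=0$. For sections $q,q'$ of $\HH$ we have
\begin{equation}\label{eq:Hlin}
D(aq)=(Da)q+\sum_k\bar\theta^ka\,\nabla_kq,\qquad m(aq,bq')=\bar q\,m(a,b)\,q' .
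\end{equation}
If $A$ is anti-self-dual, the Weitzenb\"ock formulas are
\begin{equation}\label{eq:weitz}
DD^*=\nabla^*\nabla+R,\qquad D^*D=\nabla^*\nabla+R'+F*{},
\end{equation}
where $R,R'$ involve only the curvature of $X$, and $F*$ is a pointwise action of $F$.

Put $\eta=\sqrt2\,(\partial_t\pi_t^+)F$. This is a self-dual form with $|\eta|\le C|F|$. Define
\[
P(a,\tau)=Da+\tau\eta,\qquad\text{so that}\qquad P^*u=(D^*u,\<\eta,u\>_{L^2}).
\]

\begin{Definition}
The family $(g_t)$ is \emph{regular} if $P$ is surjective at the solution underlying every ideal instanton.
\end{Definition}

From now on we assume regularity. Then all solutions are irreducible, and $W$ is a manifold of some dimension $n$ with tangent space $\ker P$. The \emph{$L^2$ metric} is $\|(a,\tau)\|^2=\|a\|_{L^2(g_t)}^2+\tau^2$. The operator $G=(PP^*)^{-1}$ preserves the splitting $\Omega^0\oplus\Omega^+$, and $\Pi=1-P^*GP$ is the orthogonal projection to $\ker P$.

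Multiplying local orthonormal frames by functions whose squares sum to one, we choose finitely many sections $q_\alpha$ of $\HH$ over $X\times T$ such that $\sum q_\alpha\otimes q_\alpha$ is the metric tensor. Quadratic sums over $\alpha$ can then be computed pointwise with $1,i,j,k$. Hence, for $y\in\HH$ and a symmetric bilinear form $S$ on $\Lambda^1$,
\begin{equation}\label{eq:frame}
\begin{gathered}
\sum|q_\alpha|^2=4,\qquad\sum q_\alpha\re(\bar q_\alpha y)=y,\qquad\sum\bar q_\alpha yq_\alpha=4\re y,\\
\sum S(\zeta q_\alpha,\zeta'q_\alpha)=\tr(S)\<\zeta,\zeta'\>.
\end{gathered}
\end{equation}

\subsection{Determinant line bundles}\label{sub:det}
Let $E$ have rank $2$, and write $c_1=c_1(E)$. Over $X\times W$ there is a universal adjoint bundle $\ug$, and Donaldson's map is $\mu(\alpha)=-\frac14p_1(\ug)/PD(\alpha)$.

Let $W_h\to W$ be the homotopy quotient of the solution space by $\GG$. Its fibre is $B(\Z/2)$, so $H^2(W,\Z)\to H^2(W_h,\Z)$ is injective. Over $X\times W_h$ there is a universal bundle $\mathbf E$. Let $L\in H^2(X,\Z)$ with $\<L,c_1\>$ even, and let $\Sigma$ be a connected surface dual to $L$. Twist the Cauchy-Riemann operator of $E|_\Sigma$ by a fixed line bundle so that its index is zero. The inverse of its determinant line descends to a line bundle $\mu(L)$ on $W$.

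The pullback of $\mu(L)$ to $W_h$ comes from the classifying space $B\GG_\Sigma$ of the gauge group of $\Sigma$. This space is simply connected, so its $H^2$ has no torsion. By the index theorem the pullback therefore has integral class $c_2(\mathbf E)/[\Sigma]$. In particular $\mu(L)$ is independent of $\Sigma$ and additive in $L$.

\subsection{Conventions for estimates}
Put
\[
\lambda=(1+\|F\|_\infty)^{-1/2},\qquad \ell=\sqrt{\log(2/\lambda)} .
\]
The sets $\{\lambda\ge\ve\}\subset W$ are compact. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of the point of $W$. As $\|F\|_2$ is constant, we have $\|F\|_4\lesssim\lambda^{-1}$.

The norm of $H^1$ and the dual norm of $H^{-1}$ are defined using $\nabla_A$. By Kato's inequality the embeddings $H^1\subset L^4$ and $L^{4/3}\subset H^{-1}$ are uniform. We write $r=\operatorname{dist}(x,y)$. By the Hardy-Littlewood-Sobolev inequality, the kernel $r^{-2}$ maps $L^{4/3}$ to $L^4$, and $r^{-3}$ maps $L^2$ to $L^4$.

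\section{Computation of the Ricci curvature}\label{sec:ricci}

The aim of this section is the following estimate. The individual terms in the curvature formula are bounded only by $\lambda^{-2}$, so the point is a cancellation.

\begin{Theorem}\label{thm:ricci}
The $L^2$ metric on $W$ satisfies $|\Ric|\lesssim\ell\lambda^{-1}$.
\end{Theorem}

\subsection{Uniform estimates}

\begin{Lemma}\label{lem:unif}
\textup{(1)} We have $\|u\|_{H^1}\lesssim\|P^*u\|$. Hence $G\colon H^{-1}\to H^1$ is uniformly bounded.

\textup{(2)} A unit tangent vector $(a,\tau)$ satisfies $\|Da\|_2\lesssim1$ and $\|a\|_4+\|Da\|_4\lesssim\lambda^{-1}$.

\textup{(3)} We have $\|Gf\|_\infty\lesssim\ell\|f\|_2+\lambda\|f\|_4$ and $\|Gf\|_2\lesssim\ell\|f\|_1+\lambda\|f\|_{4/3}$.
\end{Lemma}

\begin{proof}
(1) By \eqref{eq:weitz} it suffices to bound $\|u\|_2$. Suppose that $\|u_i\|_2=1$ and $P^*u_i\to0$ along a sequence in $W$, which we may assume converges to an ideal instanton. The $u_i$ are bounded in $H^1$, hence in $L^4$. So on a ball of radius $\ve$ both $\|u_i\|_2$ and $\int|\eta_i||u_i|$ are $O(\ve)$. A subsequence converges away from the point masses, weakly in $H^1$ and locally strongly in $L^2$. The limit satisfies $\|u\|_2=1$, $D^*u=0$ and $\<\eta,u\>=0$. It is an $H^1$ section on all of $X$, since points have zero capacity. This contradicts regularity.

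(2) We have $Da=-\tau\eta$, and \eqref{eq:weitz} gives $\|\nabla a\|_2^2\lesssim1+\|F\|_\infty$.

(3) Write $PP^*=\nabla^*\nabla+1+Z$, where $Zu=(R-1)u+\<\eta,u\>\eta$, and put $G_1=(\nabla^*\nabla+1)^{-1}$. By Kato's inequality and the maximum principle, $|G_1f|(x)\lesssim\int r^{-2}|f(y)|\,dy$. The part of $r^{-2}$ where $r>\lambda$ has $L^2$ norm $O(\ell)$. The rest has $L^{4/3}$ norm $O(\lambda)$. The inequalities of H\"older and Young give both estimates for $G_1$.

Now $Z$ is uniformly bounded on $L^2$, and $\|ZGf\|_4\lesssim\lambda^{-1}\|f\|_2$ by (1). The first estimate for $G$ follows from $G=G_1(1-ZG)$, and the second from $G=(1-GZ)G_1$.
\end{proof}

\subsection{Averaging over the quaternions}
Fix a point of $W$ and an orthonormal basis $v_i=(a_i,\tau_i)$ of its tangent space. For a bilinear form $B$ on $\Omega^1(\g)$ put
\[
\Tr B=\sum_iB(a_i,a_i),\qquad B^\av(a)=\frac14\sum_\alpha B(aq_\alpha,aq_\alpha).
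\]
The tangent space is not invariant under $\HH$, even approximately in $L^2$. However, the defect is much smaller in $L^4$ than the bound in Lemma~\ref{lem:unif}(2), and this is enough for traces.

\begin{Proposition}\label{prop:av}
If $|B(a,a')|+|B(a',a)|\le\beta\|a\|_2\|a'\|_4$ for all $a,a'$, then
\[
\Tr B=\sum_iB^\av(a_i)+O(\beta\ell).
\]
\end{Proposition}

\begin{proof}
Let $q$ be one of the $q_\alpha$ or $\bar q_\alpha$. Applying $1=\Pi+P^*GP$ to $(a_iq,0)$ gives
\[
a_iq=\sum_j\<a_iq,a_j\>a_j+c_i(q),\qquad c_i(q)=D^*u,\quad u=Gf,\quad f=D(a_iq).
\]
We claim that $c=c_i(q)$ satisfies $\|c\|_4\lesssim\ell$. By \eqref{eq:Hlin} and Lemma~\ref{lem:unif}(2) we have $\|f\|_2\lesssim1$ and $\|f\|_4\lesssim\lambda^{-1}$. So $\|u\|_\infty\lesssim\ell$. Both $c$ and $Dc=f-\<\eta,u\>\eta$ are bounded in $L^2$. Hence \eqref{eq:weitz} gives $\|\nabla c\|_2^2\lesssim1+\|F\|_2\|c\|_4^2$. Integrating by parts,
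\[
\|c\|_4^4=\<u,D(|c|^2c)\>\lesssim\|u\|_\infty\|c\|_4^2\|\nabla c\|_2\lesssim\ell\,\|c\|_4^2\,(1+\|c\|_4).
\]
This proves the claim. Since $\<a_iq,a_j\>=\<a_jq^*,a_i\>$ with $q^*=\bar q$, we can use it twice to get
\[
\sum_iB(a_iq,a_iq)=\sum_{i,j}\<a_j\bar q,a_i\>B(a_j,a_iq)+O(\beta\ell)=\sum_jB(a_j,a_j\bar qq)+O(\beta\ell).
\]
Now sum over $q=q_\alpha$ and use $\sum|q_\alpha|^2=4$.
\end{proof}

\subsection{The curvature formula}
Let $v=(a,\tau)$ and $w=(b,\sigma)$ be horizontal lifts of vector fields on $W$, of unit length at the point considered. We differentiate the equation $Pw=0$ along $v$. The derivative of $P$ in the connection contributes $m(a,b)$. The other terms are first order covariant operators with bounded smooth coefficients applied to $\tau b$ and $\sigma a$, and a bounded multiple of $F$. They are $O(1)$ in $H^{-1}$. Therefore
\begin{equation}\label{eq:II}
(1-\Pi)\partial_vw=-P^*G\,m(a,b)+O(1)
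\end{equation}
in the $L^2$ norm. The main term has norm $\lesssim\|m(a,b)\|_{4/3}\lesssim\|a\|_2\|b\|_4\lesssim\lambda^{-1}$.

The metric on $\mathcal A\times T$ is flat on each slice, and depends on $t$ through smooth endomorphisms of $\Lambda^1$. So its Christoffel symbols and its curvature are bounded in the $L^2$ norm. In particular \eqref{eq:II} also holds with $\nabla_vw$ in place of $\partial_vw$.

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
The component of $\nabla_vw$ in $P^*\Omega^+$ is the second fundamental form of the solution space. The component in $P^*\Omega^0$ is the O'Neill tensor of the quotient by $\GG$. As in \cite{GP}, the formulas of Gauss and O'Neill give, with $m_+=m-m_0$,
\begin{align*}
\<R(v,w)w,v\>={}&3\<m_0(a,b),Gm_0(a,b)\>-\<m_+(a,b),Gm_+(a,b)\>\\
&+\<m(a,a),Gm(b,b)\>+O(\lambda^{-1}).
\end{align*}
Hence $\Ric(w,w)=\Tr B+O(\lambda^{-1})$, where
\[
B(a,a')=4\<m_0(a,b),Gm_0(a',b)\>-\<m(a,b),Gm(a',b)\>+\<m(a,a'),Gm(b,b)\>.
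\]
We estimate each factor $m$ in $L^{4/3}$, using $\|b\|_2$ once and $\|b\|_4$ once in each term. This shows that Proposition~\ref{prop:av} applies with $\beta\lesssim\lambda^{-1}$. It remains to bound $B^\av(a)$ for $a=a_i$.

The third term averages to zero, because $\sum m(aq_\alpha,aq_\alpha)=4m_0(a,a)=0$. For the other two put $f=m(a,b)$. Then $\|f\|_{H^{-1}}\lesssim\lambda^{-1}$, and $\|Gf\|_2\lesssim\ell$ by Lemma~\ref{lem:unif}(3). If $J$ is a fixed smooth endomorphism of $\HH$, the commutator $[PP^*,J]\colon L^2\to H^{-1}$ is uniformly bounded. From $GJ=JG-G[PP^*,J]G$ we get
\[
\<Jf,GJf\>=\<J^*Jf,Gf\>+O(\ell\lambda^{-1}).
\]
We apply this to $Jy=\re(\bar q_\alpha y)$ and to $Jy=\bar q_\alpha y$. By \eqref{eq:Hlin},
\[
4B^\av(a)=\Big\<\sum_\alpha\big(4q_\alpha\re(\bar q_\alpha f)-|q_\alpha|^2f\big),\,Gf\Big\>+O(\ell\lambda^{-1}).
\]
The sum vanishes by \eqref{eq:frame}.
\end{proof}

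\begin{Corollary}\label{cor:forms}
For $\alpha\in H^2(X,\R)$, the class $\mu(\alpha)$ is represented by a closed $2$-form of norm $O(\lambda^{-1})$. Over an interval on which $g_t$ is constant, this form is pulled back from the fibre.
\end{Corollary}

\begin{proof}
Let $\mathbf F$ be the curvature of the universal connection \cite[\S5.2]{DK}, and represent $\alpha$ by a closed form. We take the appropriate multiple of $\int_X\alpha\wedge\<\mathbf F\wedge\mathbf F\>$. Its value on $(v,w)$ is a combination of $\int\alpha\wedge\<a\wedge b\>$ and $\int\alpha\wedge\<F,\Phi\>$. Here $\Phi\in\Omega^0(\g)$, and $d_A\Phi$ is twice the O'Neill tensor up to sign. Thus $\|\Phi\|_2\lesssim\lambda^{-1}$.
\end{proof}

\section{The Riesz energy of an instanton}\label{sec:riesz}

Let $0\le\chi\le1$ be a smooth function of $r$, equal to $1$ near $0$ and supported below the injectivity radius of every $g_t$. Put $k(x,y)=\chi(r)/r$. Let $e=-\<F\wedge F\>$. This $4$-form is defined for every connection. For an instanton it equals $|F|^2\mathrm{vol}$, and we identify it with the function $|F|^2$. We define
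\[
U(A,t)=\iint k(x,y)\,e(x)e(y),\qquad \rho=1/U .
\]

\begin{Theorem}\label{thm:rho}
On $W$ we have $\rho\asymp\lambda$ and $|\nabla\rho|\lesssim1$. Outside a compact set $|\nabla\rho|\gtrsim1$. Moreover there is a constant $C$ with
\[
\rho\,\Delta\rho\ge3|\nabla\rho|^2-C\ell\lambda .
\]
\end{Theorem}

The constant $3$ is that of the model $\R^4\times(\R^4\setminus0)/\pm1$ of framed $SU(2)$-instantons of charge one, where $\rho$ is a multiple of the radius in the second factor. The rest of this section proves the theorem.

\subsection{Variation of the density}
We identify $T_yX$ with $T_xX$ by parallel transport along the shortest geodesic, and put $\nn=\nabla_xr$. Then
\begin{equation}\label{eq:kernel}
\begin{gathered}
\nabla_xk=-\nabla_yk=-\chi r^{-2}\nn+O(1),\\
\nabla_x^2k=S+O(r^{-1}),\qquad\nabla_x\nabla_yk=-S+O(r^{-1}),
\end{gathered}
\end{equation}
where $S=\chi r^{-3}(3\,\nn\otimes\nn-1)$. Note that $\tr S=-\chi r^{-3}$. All these kernels are integrable, and differentiation in $t$ does not change their orders.

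Let $p(x)=\int k(x,y)e(y)$. As $e\le\lambda^{-4}$ and $\|e\|_1$ is constant, we have
\begin{equation}\label{eq:p}
\begin{gathered}
U+\|p\|_\infty\lesssim\lambda^{-1},\qquad\|\nabla p\|_\infty\lesssim\lambda^{-2},\\
\|\nabla p\|_4\lesssim\|e\|_{4/3}\lesssim\lambda^{-1},\qquad\|\nabla^2p\|_4\lesssim\|e\|_2\lesssim\lambda^{-2}.
\end{gathered}
\end{equation}
The same bounds hold if $k$ is replaced by a $t$-derivative.

For $a\in\Omega^1(\g)$ define a vector field $j_a$ by $\<j_a,Y\>=\<\iota_YF,a\>$. Write $j_a=\frac12e\,\xi_a$, with $\xi_a=0$ where $e=0$. Anti-self-duality gives $|\iota_YF|^2=\frac12e|Y|^2$. It also means that $F$ acts by left multiplications. Hence
\begin{equation}\label{eq:j}
|a|^2\ge\tfrac12e\,|\xi_a|^2,\qquad j_{aq}=j_aq,\qquad j_{\iota_YF}=\tfrac12e\,Y .
\end{equation}
The next lemma says that $-\xi_a$ is the velocity with which $a$ moves the density.

\begin{Lemma}\label{lem:var}
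Let $A(s)$ be a path of connections through an instanton, with $\dot A(0)=a$. For a fixed $C^2$ function $\phi$ we have at $s=0$
\begin{align*}
\int\phi\,\dot e&=-2\int\<\nabla\phi,j_a\>,\\
\int\phi\,\ddot e&=\int\big(\Delta\phi\,|a|^2-2\nabla^2\phi(a,a)-2\<\nabla\phi,j_{\ddot A}\>\big)+O(\|\nabla\phi\|_\infty\|Da\|_2\|a\|_2).
\end{align*}
\end{Lemma}

\begin{proof}
We have $\dot e=-2d\<F\wedge a\>$ and $\ddot e=-2d(\<d_Aa\wedge a\>+\<F\wedge\ddot A\>)$. Integration by parts and $*F=-F$ give the first formula and the term containing $\ddot A$. The remaining term is $2\int\<*d_Aa,d\phi\wedge a\>$. Here $*d_Aa=-d_Aa+2d_A^+a$, and with summation over repeated indices
\begin{align*}
\int\<d_Aa,d\phi\wedge a\>&=\int\phi_i\<\nabla_ia_j-\nabla_ja_i,a_j\>\\
&=\int\big(-\tfrac12\Delta\phi\,|a|^2+\phi_{ij}\<a_i,a_j\>-\phi_i\<a_i,d_A^*a\>\big).
\end{align*}
The terms containing $d_A^+a$ and $d_A^*a$ form the error.
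\end{proof}

\subsection{The Laplacian and the gradient}
For the basis $v_i=(a_i,\tau_i)$ write $\xi_i=\xi_{a_i}$, and put
\[
Q=\frac14\sum_i\iint\chi r^{-3}\,|\xi_i(x)-\xi_i(y)|^2\,e(x)e(y).
\]

\begin{Lemma}\label{lem:lap}
We have $\Delta U\le-Q+O(\ell\lambda^{-2})$.
\end{Lemma}

\begin{proof}
Lift a geodesic with unit initial velocity $(a,\tau)$ horizontally. By \eqref{eq:II} its acceleration is $(\ddot A,\ddot t)=-P^*Gm(a,a)+O(1)$. In particular $\ddot t=O(\lambda^{-1})$. The terms of $\ddot U$ in which $k$ is differentiated in $t$ are $O(\lambda^{-2})$, by \eqref{eq:p} and Lemma~\ref{lem:var}. The other terms are $2\int p\,\ddot e+2\iint k\,\dot e\,\dot e$. By Lemma~\ref{lem:var} we get $\Delta U=\Tr(B_1+B_2+B_3)+O(\lambda^{-2})$, where
\begin{align*}
B_1(a,a')&=\int\big(2\Delta p\,\<a,a'\>-4\nabla^2p(a,a')\big),\\
B_2(a,a')&=8\iint\nabla_x\nabla_yk\,\big(j_a(x),j_{a'}(y)\big),\\
B_3(a,a')&=4\<\iota_{\nabla p}F,\,D^*Gm(a,a')\>_{L^2}.
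\end{align*}
Each form satisfies the hypothesis of Proposition~\ref{prop:av} with $\beta\lesssim\lambda^{-2}$. For $B_1$ we use $\|\nabla^2p\|_4$, and for $B_3$ we use $\|\nabla p\|_\infty$. For $B_2$ we have
\[
|B_2(a,a')|\lesssim\|j_a\|_{4/3}\|j_{a'}\|_2\lesssim\|F\|_4^2\|a\|_2\|a'\|_4 .
\]

We now compute the averages for $\|a\|_2\le1$, using \eqref{eq:frame}. As before $B_3^\av(a)=0$. Next,
\[
B_1^\av(a)=\int\Delta p\,|a|^2=-\iint\chi r^{-3}|a(x)|^2e(y)+O(\lambda^{-1}).
\]
In $B_2^\av$ we use $j_{aq}=j_aq$, and replace $q_\alpha(y)$ by $q_\alpha(x)$ and $\nabla_x\nabla_yk$ by $-S$. The error is $\lesssim\iint r^{-2}|j_a(x)||j_a(y)|\lesssim\|j_a\|_{4/3}^2\lesssim\lambda^{-2}$. So
\[
B_2^\av(a)=2\iint\chi r^{-3}\<j_a(x),j_a(y)\>+O(\lambda^{-2}).
\]
We symmetrize $B_1^\av$ in $x$ and $y$. The lemma then follows from the inequality
\[
\tfrac12|a(x)|^2e(y)+\tfrac12e(x)|a(y)|^2-2\<j_a(x),j_a(y)\>\ge\tfrac14|\xi_a(x)-\xi_a(y)|^2e(x)e(y),
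\]
which is a consequence of \eqref{eq:j}.
\end{proof}

By Lemma~\ref{lem:var}, for arbitrary $(a,\tau)$ we have $dU(a,\tau)=\vartheta(a)+O(|\tau|\lambda^{-1})$, where
\begin{equation}\label{eq:dU}
\vartheta(a)=-4\int\<\nabla p,j_a\>=-\iint\<\nabla_xk,\xi_a(x)-\xi_a(y)\>\,e(x)e(y).
\end{equation}
By \eqref{eq:p},
\begin{equation}\label{eq:dUbound}
|\vartheta(a)|\lesssim\lambda^{-2}\|a\|_2,\qquad|\vartheta(a)|\lesssim\lambda^{-1}\|a\|_4 .
\end{equation}
In particular $|\nabla U|\lesssim\lambda^{-2}$.

\begin{Lemma}\label{lem:grad}
We have $|\nabla U|^2\le UQ+O(\ell\lambda^{-3})$.
\end{Lemma}

\begin{proof}
By \eqref{eq:dUbound}, Proposition~\ref{prop:av} applies to $\vartheta\otimes\vartheta$ with $\beta\lesssim\lambda^{-3}$. Thus
\[
|\nabla U|^2=\frac14\sum_{i,\alpha}\vartheta(a_iq_\alpha)^2+O(\ell\lambda^{-3}).
\]
Put $\zeta=\xi_i(x)-\xi_i(y)$. We use \eqref{eq:kernel} in \eqref{eq:dU}, and again replace $q_\alpha(y)$ by $q_\alpha(x)$. This gives
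\[
\vartheta(a_iq_\alpha)=\iint\chi r^{-2}\<\nn,\zeta q_\alpha(x)\>\,e(x)e(y)+O(\lambda^{-1}),
\]
since the error is $\lesssim\iint r^{-1}e(x)|j_{a_i}(y)|$. By \eqref{eq:frame}, $\sum_\alpha\<\nn,\zeta q_\alpha\>^2=|\zeta|^2$. The inequalities of Minkowski and Cauchy-Schwarz now give
\begin{align*}
\Big(\sum_\alpha\vartheta(a_iq_\alpha)^2\Big)^{1/2}-O(\lambda^{-1})&\le\iint\chi r^{-2}|\zeta|\,e(x)e(y)\\
&\le U^{1/2}\Big(\iint\chi r^{-3}|\zeta|^2e(x)e(y)\Big)^{1/2}.
\end{align*}
The first term on the left is $O(\lambda^{-2})$. So squaring introduces an error $O(\lambda^{-3})$, and we conclude by summing over $i$.
\end{proof}

\subsection{Lower bounds}

\begin{Lemma}\label{lem:lower}
For small $\lambda$ we have $U\gtrsim\lambda^{-1}$ and $|\nabla U|\gtrsim\lambda^{-2}$.
\end{Lemma}

\begin{proof}
It suffices to show that every sequence with $\lambda\to0$ has a subsequence on which $\lambda U$ and $\lambda^2|\nabla U|$ are bounded away from zero. Rescale normal coordinates at a maximum of $|F|$ by $\lambda^{-1}$. A subsequence converges on compact sets to a nonflat instanton of finite energy on $\R^4$, with curvature $F_\infty$ and density $e_\infty$. By removal of the singularity at infinity, $|F_\infty|\le C'(1+|x|)^{-4}$. Here and below $C'$ may depend on the limit. Fatou's lemma gives
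\[
\liminf\lambda U\ge U_\infty:=\iint\frac{e_\infty(x)e_\infty(y)}{|x-y|}>0 .
\]

To bound the gradient we dilate this bubble. Let $\psi$ be a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2]$. In the rescaled coordinates put $Y=\psi(|x|/R)\sum x^i\partial_i$, and let $a=\iota_YF$. Then $\|a\|_2\lesssim R\lambda$. By \eqref{eq:j} and \eqref{eq:dU}, for fixed $R$,
\[
\lambda\vartheta(a)\to\iint\frac{\<x-y,Y(x)-Y(y)\>}{|x-y|^3}\,e_\infty(x)e_\infty(y).
\]
Mass escaping to infinity does not contribute, since $Y$ has compact support, the kernel decays and the total mass is bounded. As $R\to\infty$ the limit tends to $U_\infty$, by dominated convergence.

Because $d_AF=d_A^*F=0$ and $\nabla_YF$ is anti-self-dual, $Da$ is pointwise linear in $\nabla Y\otimes F$. It vanishes where $\nabla Y$ is the identity. For $|x|\le R$ we have $\nabla Y=1+O(R^2\lambda^2)$, and $\nabla Y$ is bounded everywhere. Hence
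\[
\limsup\lambda^{-1}\|Da\|_{4/3}\lesssim\|F_\infty\|_{L^{4/3}(R\le|x|\le2R)}\le C'/R .
\]
So the tangent vector $v=\Pi(a,0)=(a,0)-P^*GDa$ eventually differs from $(a,0)$ by at most $C'\lambda/R$ in norm. We fix $R$ large. By \eqref{eq:dUbound} we then have $\lambda\,dU(v)\ge U_\infty/2$ eventually, while $\|v\|\lesssim R\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
The bounds for $\rho$ and $\nabla\rho$ follow from \eqref{eq:p}, \eqref{eq:dUbound} and Lemma~\ref{lem:lower}. By Lemmas~\ref{lem:lap} and~\ref{lem:grad},
\[
\rho^{-4}\big(3|\nabla\rho|^2-\rho\Delta\rho\big)=U\Delta U+|\nabla U|^2\le C\ell\lambda^{-3}.\qedhere
\]
\end{proof}

\section{The fundamental class and the invariants}\label{sec:inv}

\subsection{The fundamental class}
We call a unitary connection over $W$ \emph{tame} if its curvature is $o(\lambda^{-2})$ as $\lambda\to0$. By a tame connection on a $Spin^c$-structure we mean one on its determinant line.

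\begin{Theorem}\label{thm:main}
Let $E$ have any rank and let the metric on $X$ be regular. Let $\DD$ be the Dirac operator of the $L^2$ metric for a $Spin^c$-structure on $M$ with a tame connection, possibly twisted by a vector bundle with a tame connection.

\textup{(1)} $\DD$ is essentially self-adjoint on compactly supported smooth spinors, and its closure has compact resolvent. The same holds on $W$.

\textup{(2)} $\DD$ defines a class $[\DD]\in K_n(N)$, whose restriction to $M$ is the usual class of the Dirac operator of an open manifold. It does not depend on the tame connection on the determinant line.
\end{Theorem}

Let $\mathcal C$ be the algebra of continuous functions on $N$ which are smooth with bounded gradient on $M$. We fix a family of diffeomorphisms $\varphi_z$ of $X$, parametrized by a ball $B$ in a Euclidean space, such that $\varphi_0=\mathrm{id}$ and each map $z\mapsto\varphi_z(x)$ is a submersion. The flows of small linear combinations of vector fields spanning $TX$ give such a family.

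\begin{Lemma}\label{lem:dense}
$\mathcal C$ is dense in $C(N)$.
\end{Lemma}

\begin{proof}
For smooth $\phi$ the function $\int\phi\,e$ belongs to $\mathcal C$, by Lemma~\ref{lem:var}. For a piecewise smooth loop $\gamma$ and $h\in C_c^\infty(B)$ consider
\[
\int_Bh(z)\tr\operatorname{Hol}_A(\varphi_z\gamma)\,dz .
\]
By the submersion property its derivative in the direction $a$ is $O(\|a\|_1)$. For almost every $z$ the loop $\varphi_z\gamma$ avoids a given finite set. So this function extends continuously to $N$, by bounded convergence.

Letting $h$ tend to a delta function, we see that these functions determine the traces of all holonomies. Hence they determine the connection underlying an ideal instanton, up to gauge equivalence. The functions $\int\phi\,e$ then determine its point masses. Now apply the Stone-Weierstrass theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
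By the Lichnerowicz formula and Theorem~\ref{thm:ricci}, $\DD^2=\nabla^*\nabla+o(\rho^{-2})$. Together with Theorem~\ref{thm:rho}, this verifies the hypotheses of Proposition~\ref{prop:esa} and proves (1).

Functions in $\mathcal C$ preserve the domain of $\DD$ and have bounded commutator with it. By Lemma~\ref{lem:dense} and \cite{BJ}, $\DD(1+\DD^2)^{-1/2}$ is a Fredholm module over $C(N)$. For its restriction to $C_0(M)$ see \cite[\S10.8]{HR}. A segment between two tame connections on a line bundle consists of uniformly tame connections. By Proposition~\ref{prop:deform}(1) it gives a homotopy of Fredholm modules.
\end{proof}

\subsection{The $Spin^c$-structure}
In the rest of this section $E$ has rank $2$ and $b^+-b_1$ is odd. The second condition says that $\dim M=2d$ is even. We orient the moduli spaces by a homology orientation of $X$, as in \cite[\S7.1]{DK}. For almost complex $X$, the existence of a $Spin^c$-structure on $M$ is shown in \cite[\S4.2]{KMMTZ}, where related work of Freed, Hopkins and Moore is reported. We need a canonical choice.

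\begin{Proposition}\label{prop:spinc}
A $Spin^c$-structure $\s$ on $X$ determines $Spin^c$-structures $S(\s)$ on $M$ and on $W$, compatible with restriction to regular fibres. They have the following properties.

\textup{(1)} The determinant line of $S(\s)$ has rational class $2\mu(c_1(\s))$.

\textup{(2)} $S(\s\otimes L)=S(\s)\otimes\mu(2L)$.

\textup{(3)} If $X$ is K\"ahler and $\s$ is canonical, then $S(\s)$ is given by the complex structure of $M$.
\end{Proposition}

\begin{proof}
We use real analytic $K$-homology \cite[App.~B]{HR}. Let $\delta\in KO_0(X)$ be the class of $-d^*+\sqrt2d^+$. Let $\partial_\s$ be the Dirac operator of $X$ from negative to positive spinors, regarded as a real operator. Over a ball, Clifford multiplication on a unit positive spinor identifies their symbols. So $\delta-[\partial_\s]$ comes from the complement of the ball, which retracts to a $3$-complex. The groups $KO_{-1}$, $KO_{-2}$, $KO_{-3}$ of a point vanish. Hence the difference is a multiple of the class of a point $x$, and comparison of indices shows that the multiple is even.

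We can therefore choose a homotopy of cycles from $\delta$ to $\partial_\s+l\,\C_x$ for some $l\in\Z$. Twisted by $\ug$, it deforms the family $D_A$ to a complex linear Fredholm family. This gives a stable complex structure on $TM=\ind D_A$, and on $TW$, which is stably $\ind D_A\oplus\R$. The variation of the metric is harmless, as the space of metrics is contractible. We define $S(\s)$ to be the associated $Spin^c$-structure. If it induces the wrong orientation we take the opposite structure, which on $M$ just reverses the grading.

Two homotopies differ by a class $y\in KO_1(X)$. The resulting structures differ by a stable automorphism $W\to O$ of the tangent bundle, which is the slant product of $\ug$ with $y$. By the vanishing quoted above, $y$ comes from the $1$-skeleton $X^1$. For a loop $\gamma$ in $W$, the bundle $\ug$ is trivial on $X^1\times\gamma$, because $SU(2)$ is simply connected. So the automorphism is homotopic to a constant on every loop. Such an automorphism preserves $Spin^c$-structures up to orientation. Thus $S(\s)$ is well defined.

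The index theorem for families gives $c_1(\ind(\partial_\s\otimes\ug))=-\frac12\int_Xc_1(\s)p_1(\ug)$. As $\det(\ug_x\otimes\C)$ is trivial, (1) follows. In the situation of (3) the two operators are isomorphic, and we take the constant homotopy.

For (2), let $\Sigma\ni x$ be a connected surface dual to $L$. In complex $K$-homology, $[\partial_{\s\otimes L}]-[\partial_\s]$ comes from $K_0(\Sigma)$. Moreover $KO_0(\Sigma)=\Z[x]$. So we can pass from the cycle for $\s$ to that for $\s\otimes L$ by a real homotopy supported on $\Sigma$, followed by a complex linear homotopy. The latter does not change the $Spin^c$-structure. The former changes it by a line bundle whose pullback to $W_h$ comes from $B\GG_\Sigma$. Its square has class $4c_2(\mathbf E)/[\Sigma]$ there, by the computation in (1). By \S\ref{sub:det} this line bundle is $\mu(2L)$.
\end{proof}

\subsection{The invariants}
By Corollary~\ref{cor:forms}, $S(\s)\otimes\mu(L)$ has a tame connection.

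\begin{Definition}
For a regular metric $g$ and $\<L,c_1\>$ even, the \emph{$K$-theoretic Donaldson invariant} is
\[
\chi^g_{c_1,d}(\s,L)=\dim\ker_{L^2}\DD^+-\dim\ker_{L^2}\DD^-\in\Z,
\]
where $\DD$ is the Dirac operator of $S(\s)\otimes\mu(L)$ with any tame connection.
\end{Definition}

\begin{Theorem}\label{thm:inv}
\textup{(1)} Two regular metrics joined by a regular path give the same invariants.

\textup{(2)} Let $X$ be simply connected and $c_1\not\equiv0\bmod2$. Then generic metrics are regular. If $b^+>1$, then $\chi^g_{c_1,d}(\s,L)$ is independent of $g$, and so is an invariant of the smooth manifold $X$ with its homology orientation. If $b^+=1$, it takes the same value at regular metrics joined by a path which meets no wall.

\textup{(3)} We have $\chi^g_{c_1,d}(\s\otimes L',L)=\chi^g_{c_1,d}(\s,L+2L')$.

\textup{(4)} The function $l\mapsto\chi^g_{c_1,d}(\s,lL)$ is a polynomial of degree at most $d$. Its coefficient of $l^d$ is the Donaldson invariant $\<\mu(L)^d,[N]\>/d!$.
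\end{Theorem}

For (4) we need the following fact. It is familiar in gauge theory (cf.\ \cite[\S1.3]{GNY}), but we include a proof.

\begin{Lemma}\label{lem:ext}
The line bundle $\mu(L)$ extends to $N$.
\end{Lemma}

\begin{proof}
The construction of \S\ref{sub:det} for the surfaces $\varphi_z\Sigma$ gives a line bundle $\mathcal L$ on $B\times M$. It carries Quillen's connection $\nabla$ in the direction of $B$ \cite{Qu}. Both extend to the open set $O\subset B\times N$ of pairs $(z,y)$ such that $\varphi_z\Sigma$ avoids the point masses of $y$. Each slice $O_y$ is connected, as its complement in $B$ has codimension at least two.

For $y\in M$ the curvature $\Omega_y$ is obtained by pulling back a constant multiple of $e$ along the submersion $B\times\Sigma\to X$, integrating over $\Sigma$, and adding a fixed form. So $\Omega_y$ extends to a continuous family of closed currents on $B$, parametrized by $N$, which are smooth on $O$. Shrink $B$ slightly. The regularized Poincar\'e operator of \cite{CM} gives primitives $\theta_y$ of $\Omega_y$. That operator is pseudodifferential, so $\theta_y$ and its derivatives in $z$ are continuous on $O$.

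The connection $\nabla-\theta_y$ is flat on $O_y$. Its holonomy is trivial for $y\in M$, and hence for all $y$ by continuity. Its lines of parallel sections form a line bundle on $N$. This bundle is isomorphic to $\mathcal L|_{\{z\}\times N}$ wherever the latter is defined.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
(1) Regularity is an open condition, by the argument for Lemma~\ref{lem:unif}(1). So we may make the path constant near its ends. Traversing it forwards and backwards gives a regular family over a circle. On $W$ choose the tame connection given by Corollary~\ref{cor:forms}. Near the two given fibres all the data are products, and we apply Proposition~\ref{prop:deform}(2).

(2) There are no flat connections with $w_2\ne0$. So the statement follows from (1) and the generic metrics theorem for metrics and for paths \cite[\S4.3]{DK}.

(3) This is Proposition~\ref{prop:spinc}(2).

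(4) Let $[\DD]\in K_0(N)$ be the class of $S(\s)$. A line bundle on $N$ is the image of a projection with entries in $\mathcal C$, and the induced connection has bounded curvature. Since the index does not depend on the tame connection, $\chi^g_{c_1,d}(\s,lL)$ is the pairing of $[\DD]$ with the $l$-th power of the extension of $\mu(L)$. By the Chern character isomorphism this equals $I(e^{l\mu(L)})$, for a linear form $I$ on the even rational \v Cech cohomology of $N$.

By regularity $N\setminus M$ has dimension at most $2d-4$. So this cohomology vanishes above degree $2d$, and equals $H_c^{2d}(M,\Q)$ in degree $2d$. There $I$ is integration over $M$, because $[\DD]$ restricts to the fundamental class of $M$.
\end{proof}

The number $\<\mu(L)^d,[N]\>$ is the usual count of \cite[\S9.2]{DK}. Indeed, by the last sentence of the proof of Lemma~\ref{lem:ext}, the cup product localizes to the intersection of the divisors attached to $d$ generic surfaces $\varphi_z\Sigma$.

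\begin{Remark}
Simple connectivity is used only to produce regular metrics and paths. If $c_1$ is even, we follow the device of \cite{MM} and define the invariant on $X\#\overline{\C\mathbb P}{}^2$, with the classes $c_1+C$ and $c_1(\s)-C$, where $C$ is the exceptional class. This is the definition proposed in \cite[\S1.4]{GNY}. We thus obtain invariants for every $c_1$ and every $Spin^c$-structure on a simply connected $4$-manifold with odd $b^+>1$.
\end{Remark}

\section{Comparison with the holomorphic Euler characteristic}\label{sec:alg}

Let $X$ be a smooth projective surface with a K\"ahler form $\omega_X$ in an ample class $H$. Let $E$ have any rank, with a fixed holomorphic determinant. By Donaldson's theorem, the metric is regular exactly when every slope polystable bundle $\mathcal E$ with this rank and determinant and $c_2\le c_2(E)$ is stable with $H^2(\End_0\mathcal E)=0$. For a stable bundle the vanishing is automatic if $K_X\cdot H<0$ or $K_X$ is trivial.

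We assume regularity. Then the Gieseker moduli space $\overline M$ is smooth and projective, of dimension $d=n/2$, and contains $M$ as a dense Zariski open set. By the work of Li and Morgan, $N$ is the topological space of a projective variety, and there is a birational morphism $\pi\colon\overline M\to N$ sending a sheaf to its double dual and the cycle of the quotient \cite{Li,Mo}. For arbitrary rank see \cite[\S8.2]{HL} and \cite{GSTW}. The fibres of $\pi$ are products of punctual Quot schemes, hence connected. So we may take $N$ to be normal.

The $L^2$ metric is K\"ahler, with form $\omega_M$. The form $\nu=\<\mathbf F\wedge\mathbf F\>$ on $X\times M$ is closed of type $(2,2)$, and $\omega_M$ is a constant multiple of $\int_X\omega_X\wedge\nu$; see \cite[\S6.5]{DK} and \cite{ST}.

\begin{Theorem}\label{thm:hodge}
Let $V$ be a holomorphic vector bundle on $N$ with a smooth Hermitian metric. Then its Chern connection over $M$ is tame. For every $q$, the space of $V$-valued $L^2$ forms of type $(0,q)$ on $M$ annihilated by $\bar\partial+\bar\partial^*$ is isomorphic to $H^q(\overline M,\pi^*V)$.
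\end{Theorem}

Here smooth means locally the restriction of a smooth function on an ambient manifold. As in the work of Pardon and Stern on Fubini-Study metrics \cite{PS}, we pass through forms of type $(d,q)$.

We will restrict bundles to curves. Let $y\in N$ have underlying bundle $\mathcal E$, and fix a divisor $L$. For $l\gg0$ we have $H^1(\End_0\mathcal E(-L-lH))=0$. So a general $C\in|L+lH|$ is smooth, avoids the point masses of $y$, and $\mathcal E|_C$ is simple. We call such a curve \emph{good} for $y$. Restriction to $C$ maps a neighbourhood of $\pi^{-1}(y)$ holomorphically to the local moduli space of $\mathcal E|_C$.

\begin{Lemma}\label{lem:pot}
Each $y\in N$ has a neighbourhood $\mathcal U$ such that $\omega_M=i\partial\bar\partial\phi$ for a bounded smooth function $\phi$ on $\mathcal U\cap M$.
\end{Lemma}

\begin{proof}
Let $C\in|lH|$ be good for $y$, with defining section $s$. For a suitable norm, the Poincar\'e-Lelong formula gives $\frac i{2\pi}\partial\bar\partial\log|s|^2=[C]-l\omega_X$. Multiplying by $\nu$ and integrating over $X$, we get
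\[
l\int_X\omega_X\wedge\nu=\int_C\nu+\frac i{2\pi}\partial\bar\partial\int_X\log|s|^2\,e .
\]
Near $y$ the density $e$ is uniformly bounded in a neighbourhood of $C$, and its total mass is fixed. So the last integral is bounded.

By Quillen's formula \cite{Qu}, $\int_C\nu$ is a constant multiple of the curvature of the Quillen metric on $\det R\Gamma(C,\ug\otimes\C)$. This line bundle has a holomorphic frame pulled back from the local moduli space of $\mathcal E|_C$. The logarithm of the norm of the frame is a continuous gauge invariant function of $A|_C$. Hence it too is bounded near $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
Locally on $N$, the curvature of $V$ is bounded by a multiple of $\sum|\nabla z_j|^2$, where the $z_j$ are ambient holomorphic coordinates. Since $|\nabla\rho|\lesssim1$, for small fixed $c$ the ball of radius $c\rho(x)$ about $x\in M$ is relatively compact, and $\rho\asymp\rho(x)$ on it. The $z_j$ are harmonic. By Theorem~\ref{thm:ricci} and the gradient estimate of Cheng and Yau \cite{CY}, $\rho(x)|\nabla z_j(x)|$ is bounded by a multiple of the oscillation of $z_j$ on this ball. By Lemma~\ref{lem:dense}, continuous functions on $N$ are uniformly continuous for the $L^2$ metric. So the oscillation tends to zero with $\rho(x)$, and $V$ is tame. The canonical bundle of $M$ is tame by Theorem~\ref{thm:ricci}.

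Let $\mathcal F^q$ be the sheaf on $N$ of $V^*$-valued $(d,q)$-forms $u$ on $M$ such that $u$ and $\bar\partial u$ are square integrable locally on $N$. It is fine, because $\mathcal C$ contains partitions of unity. The $L^2$ norm of a $(d,0)$-form does not depend on the metric. So a holomorphic $d$-form is locally square integrable exactly when it extends to $\overline M$. Thus the kernel of $\bar\partial$ on $\mathcal F^0$ is $\pi_*K_{\overline M}\otimes V^*$.

We claim that $\mathcal F^\bullet$ is exact in positive degrees. Let $\mathcal U$ be the intersection of $N$ with a small ball in an affine chart. Then $\pi^{-1}\mathcal U$ is a weakly pseudoconvex open subset of a compact K\"ahler manifold, and $\mathcal U\cap M$ is obtained from it by removing an analytic subset of $\overline M$. By \cite[Th.~1.3, 1.5]{De}, $\mathcal U\cap M$ carries some complete K\"ahler metric. On such a manifold, for any K\"ahler form $i\partial\bar\partial\phi$ and $q>0$, every $\bar\partial$-closed $(d,q)$-form in $L^2(e^{-\phi})$ is $\bar\partial$ of a form in $L^2(e^{-\phi})$ \cite[Th.~4.1]{De}. We may assume $V$ trivial on $\mathcal U$, so Lemma~\ref{lem:pot} proves the claim.

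By the Grauert-Riemenschneider theorem $R^i\pi_*K_{\overline M}=0$ for $i>0$. Therefore
\[
H^q(\mathcal F^\bullet(N))=H^q(\overline M,K_{\overline M}\otimes\pi^*V^*).
\]
The left side is the cohomology of the maximal extension of $\bar\partial$. The sum of this extension and its adjoint is a self-adjoint extension of $\bar\partial+\bar\partial^*$. By Theorem~\ref{thm:main} it is the only one, and it has compact resolvent. So the cohomology is the space of $L^2$ harmonic $(d,q)$-forms with values in $V^*$. The Hodge star identifies the dual of this space with the $L^2$ harmonic $(0,d-q)$-forms with values in $V$. Serre duality on $\overline M$ finishes the proof.
\end{proof}

\begin{Corollary}\label{cor:alg}
Let $E$ have rank $2$, let $\s_0$ be the canonical $Spin^c$-structure, and give $M$ the complex orientation. Then the determinant line bundle $\mu(L)$ of \cite{GNY} is pulled back from $N$, and
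\[
\chi^g_{c_1,d}(\s_0,L)=\chi(\overline M,\mu(L)),\qquad\chi^g_{c_1,d}(\s_0\otimes L,0)=\chi(\overline M,\mu(2L)).
\]
Here $L$ is a holomorphic line bundle, with $\<L,c_1\>$ even wherever $\mu(L)$ occurs.
\end{Corollary}

\begin{proof}
Given $y\in N$, write $L=\mathcal O(C_1-C_2)$, where the $C_i$ are good for $y$ and $\<C_i,c_1\>$ is even. Near $\pi^{-1}(y)$ the bundle $\mu(C_i)$ is pulled back from a local moduli space on $C_i$, so it is trivial there. As $\pi_*\mathcal O_{\overline M}=\mathcal O_N$, the bundle $\mu(L)$ descends to $N$. Now combine Theorem~\ref{thm:hodge} with Proposition~\ref{prop:spinc}.
\end{proof}

The second formula is the one predicted in \cite[\S1.3]{GNY}. In particular, the numbers computed in \cite{GNY} for $K3$ surfaces and rational surfaces are $L^2$-indices whenever the metric is regular.

\appendix
\section{Dirac operators on incomplete manifolds}\label{app}

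In this appendix $W$ is any Riemannian manifold of dimension $n$, with a smooth bounded function $\rho>0$. We assume that the sets $\{\rho\ge\ve\}$ are compact, and that as $\rho\to0$
\[
|\nabla\rho|\asymp1,\qquad\rho\Delta\rho\ge(3-o(1))|\nabla\rho|^2 .
\]
Let $\DD$ be the Dirac operator of a Hermitian Clifford module with compatible connection. We assume that $\DD^2=\nabla^*\nabla+\mathcal R$ with $\mathcal R=o(\rho^{-2})$. All norms are $L^2$ norms.

\subsection{Self-adjointness}
We use a Hardy inequality, as is done for instance in \cite{DS}. Codimension four is exactly the borderline case for this method. The necessary margin comes from the refined Kato inequality.

\begin{Proposition}\label{prop:esa}
$\DD$ is essentially self-adjoint on $C_c^\infty$, and its closure has compact resolvent. On its domain,
\begin{equation}\label{eq:coer}
\|\nabla\psi\|+\|\psi/\rho\|\le C(\|\DD\psi\|+\|\psi\|).
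\end{equation}
\end{Proposition}

\begin{proof}
Fix $0<\delta<1/10$ with $\kappa:=(1+\frac1n)(1-\delta)^2-1-\delta>0$. Put $w=|\nabla\rho|/\rho$. Choose $\rho_0$ so that on $\{\rho<\rho_0\}$ we have
\[
w\asymp\rho^{-1},\qquad|\mathcal R|\le\delta w^2,\qquad\operatorname{div}(\nabla\rho/\rho)\ge2(1-\delta)w^2 .
\]
Let $\partial$ denote the derivative along $\nabla\rho/|\nabla\rho|$. Let $f\ge0$ be Lipschitz with compact support in this region. Integrating the last inequality against $f^2$ gives $(1-\delta)\|wf\|^2\le-\int wf\,\partial f$. Hence
\begin{equation}\label{eq:hardy}
(1-\delta)\|wf\|\le\|(\partial f)_-\|,
\end{equation}
where $(\cdot)_-$ is the negative part. We apply this to $|\psi|$ times a fixed cutoff, and use $\|\nabla\psi\|^2=\|\DD\psi\|^2-\<\mathcal R\psi,\psi\>$. This gives \eqref{eq:coer} on $C_c^\infty$. By Rellich's lemma, the domain of the closure is then compactly embedded in $L^2$.

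It remains to show that an $L^2$ solution of $\DD\psi=\pm i\psi$ vanishes. Put $u=|\psi|$. In any orthonormal frame $|\nabla_1\psi|\le u+\sum_{j\ge2}|\nabla_j\psi|$, so $|\nabla_1\psi|^2\le n(u^2+\sum_{j\ge2}|\nabla_j\psi|^2)$. Taking the first vector along $\nabla u$, we get
\[
|\nabla\psi|^2+u^2\ge(1+\tfrac1n)|\nabla u|^2 .
\]
Let $h\ge0$ be Lipschitz with compact support in $\{\rho<\rho_0\}$, and put $f=hu$. We pair the equation $\nabla^*\nabla\psi+\mathcal R\psi+\psi=0$ with $h^2\psi$, and obtain
\begin{equation}\label{eq:cacc}
\|\nabla f\|^2+\tfrac1n\|h\nabla u\|^2\le\|u\nabla h\|^2+\delta\|wf\|^2 .
\end{equation}

For $2\ve'<\ve<\rho_0/2$ we choose $h$ as a continuous piecewise linear function of $\rho$. It is $0$ on $[0,\ve']$, equals $\rho/\ve$ on $[2\ve',\ve]$, equals $1$ on $[\ve,\rho_0/2]$, vanishes beyond $3\rho_0/4$, and is linear on the two remaining intervals. Then
\[
\|u\nabla h\|^2\le\|wf\|^2+C\ve^{-2}\int_{\rho\le2\ve'}u^2+C,
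\]
with $C$ independent of $\ve$ and $\ve'$. On $\{\rho\le\rho_0/2\}$ we have $\partial h\ge0$, so there $(\partial f)_-$ is bounded both by $|\nabla f|$ and by $h|\nabla u|$. Thus the left side of \eqref{eq:cacc} is at least $(1+\frac1n)\|(\partial f)_-\|^2-C$. With \eqref{eq:hardy} we get
\[
\kappa\|wf\|^2\le C+C\ve^{-2}\int_{\rho\le2\ve'}u^2 .
\]
Letting first $\ve'\to0$ and then $\ve\to0$ shows that $\psi/\rho\in L^2$. So the cutoffs of $\psi$ at $\rho\sim\ve$ converge to $\psi$ in the graph norm. Thus $\psi$ lies in the domain of the closure of $\DD$. This operator is symmetric, so $\psi=0$.
\end{proof}

\subsection{Deformation and cobordism}
The proof of part (2) below is a Witten deformation, as in Braverman's proof of cobordism invariance for compact manifolds \cite{Br}.

\begin{Proposition}\label{prop:deform}
\textup{(1)} Let $\DD_s$, $s\in[0,1]$, come from a smooth family of connections with $\mathcal R_s=o(\rho^{-2})$ uniformly. Then $(\DD_s+i)^{-1}$ is continuous in norm.

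\textup{(2)} Let $\DD$ be a $Spin^c$ Dirac operator with $n$ odd, and let $t\colon W\to S^1$ be smooth with bounded gradient. Suppose that all the data are products $M_j\times I_j$ over disjoint intervals $I_0,I_1$. Then the Dirac operators $\DD_j$ of the $M_j$ have the same index, provided that they are essentially self-adjoint with compact resolvent.
\end{Proposition}

\begin{proof}
(1) The $\DD_s$ have the common core $C_c^\infty$. So $R_s=(\DD_s+i)^{-1}$ and $R_s^*$ are strongly continuous. The estimate \eqref{eq:coer} is uniform in $s$, so all $R_s$ map the unit ball into one compact set. Strong convergence is uniform on compact sets. Hence $\|(R_s-R_{s'})^*(R_s-R_{s'})\|\to0$ as $s\to s'$.

(2) Choose interior points $t_j\in I_j$. Let $f$ be a smooth function on $S^1$ which equals $t-t_0$ near $t_0$, equals $t_1-t$ near $t_1$, and has no other zeros. The operator $B_s=\DD+isf$ is a relatively compact perturbation of $\DD$, so it has index zero. If $c$ denotes Clifford multiplication, then
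\[
\|B_s\psi\|^2=\|\DD\psi\|^2+s^2\|f\psi\|^2+s\<ic(df)\psi,\psi\>,
\]
and the same holds for $B_s^*$ with the last sign reversed.

Consider the models $M_j\times\R$ with linear $f$. There $ic(dt)$ is the grading of the spinors on $M_j$, up to a universal sign. Put $h_j^\pm=\dim\ker\DD_j^\pm$. Separation of variables reduces the models to the harmonic oscillator. For the two models together, the two quadratic forms have kernels of dimensions $h_0^++h_1^-$ and $h_0^-+h_1^+$. For large $s$ the rest of the spectrum lies above a constant $\kappa_0>0$.

Both on $W$ and on the models, a unit vector of energy at most $\kappa_0$ has $\|f\psi\|^2=O(1/s)$. So multiplying it by a fixed cutoff in $t$, equal to one near $t_0$ and $t_1$, changes its norm by $o(1)$ and increases its energy by at most $o(1)$. We apply the min-max principle in both directions. For large $s$, the numbers of eigenvalues of $B_s^*B_s$ and $B_sB_s^*$ below $\kappa_0/2$ are then the two dimensions above. These numbers are equal, because $\ind B_s=0$. Hence $h_0^+-h_0^-=h_1^+-h_1^-$.
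\end{proof}

\end{document}
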